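\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}

\title[The Jones polynomial of arborescent links]{Infinitesimal Tangle Calculus:\\ the Jones Polynomial Detects Unlinks\\ among Arborescent Links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an arborescent knot with trivial Jones polynomial is the unknot, and that an arborescent link with the Jones polynomial of an unlink is an unlink. The proof expands the polynomial at $t=-1$. It treats the addition of tangles as the flow of a $q$-deformed translation field, and obtains a positive invariant of tangles from the $q$-rational transition map of Thomas.
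\end{abstract}

\maketitle

\section{Introduction and results}

Conway's calculus \cite{Conway} builds tangles by twisting, rotating and adding. The first two operations act on the fraction of a tangle through the modular group, and they produce the rational tangles. All three together produce the \emph{algebraic tangles}, whose closures are the \emph{arborescent links} \cite{BS}. This class contains the two-bridge, pretzel and Montesinos links, as well as the Conway and Kinoshita--Terasaka knots.

Jones asked whether a non-trivial knot can have Jones polynomial $V(t)=1$ \cite{Jones}. For links the analogous phenomenon does occur: there are non-trivial links with the Jones polynomial of an unlink \cite{Thistlethwaite,EKT}. We settle both questions for arborescent links.

\begin{Theorem}\label{Thm:intro}
An arborescent link with the Jones polynomial of an unlink is an unlink. In particular, every non-trivial arborescent knot has $V\neq 1$.
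\end{Theorem}

Since $|V_K(-1)|$ is the determinant of a knot $K$, the difficulty lies with the knots of determinant one. For these we prove a sharp inequality (see Theorem \ref{Thm:main} and Remark \ref{Rk:knots}):

\begin{Theorem}\label{Thm:intro2}
Every non-trivial arborescent knot $K$ of determinant $1$ satisfies
\[
\Theta(K):=V_K'(-1)^2+V_K'(-1)-V_K''(-1)\geq 48.
\]
Equality holds only for the $(3,5)$-torus knot and its mirror image.
\end{Theorem}

Put $q=-t$. The Kauffman bracket deforms the fraction of a tangle to a rational function of $q$, on which twisting and rotating act by the matrices
\[
T_q=\begin{pmatrix}q&1\\0&1\end{pmatrix}\qquad\text{and}\qquad S_q=\begin{pmatrix}0&-1\\q&0\end{pmatrix}.
\]
Rational tangles thus give the $q$-rational numbers of Morier-Genoud and Ovsienko \cite{MGO}, see \cite{Sikora}. To go beyond rational tangles we use two objects from the work of Thomas \cite{Thomas} on the infinitesimal modular group, namely the vector field and the transition map
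\[
D_{-1}=(1+(q-1)x)\partial\qquad\text{and}\qquad g_q=\begin{pmatrix}q&1-q\\q-1&1\end{pmatrix}.
\]
Adding a tangle amounts to flowing along $D_{-1}$. The map $g_q$ intertwines the actions of the modular group at $q$ and at $q^{-1}$. Differentiating this symmetry at $q=1$ attaches to each tangle $X$ an integer $\eta(X)$, unchanged by twists and rotations, which we call its \emph{defect}. Rational tangles have defect $-1$, while algebraic tangles which admit no obvious simplification have defect at least $8$ (see Proposition \ref{Prop:positive}).

The defect governs the behavior of $\Theta$ under gluing. Writing $N$ for the numerator closure, we have (see Theorem \ref{Thm:gluing}):

\begin{Theorem}
Let $X$, $Y$ be algebraic tangles such that $N(X+Y)$ has determinant $1$, and let $X_0$, $Y_0$ be the rational tangles with the same fractions. Then
\[
\Theta(N(X+Y))=\Theta(N(X+Y_0))+\Theta(N(X_0+Y))+\tfrac12(\eta(X)+1)(\eta(Y)+1).
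\]
\end{Theorem}

All terms on the right turn out to be non-negative, so no cancellation can take place. An induction reduces Theorem \ref{Thm:intro2} to sums of three rational tangles, for which we estimate $\Theta$ directly.

Non-triviality of the Jones polynomial is known for alternating and adequate links \cite{Kauffman,LT}, for semiadequate links, which cover the Montesinos and $3$-braid cases \cite{LT,Stoimenow}, and for almost alternating links \cite{LS}. These proofs examine the extreme coefficients of the polynomial. Tuzun and Sikora checked all knots with at most $24$ crossings by computer \cite{TS}. For arborescent knots in general the question was, to our knowledge, open. Such knots can come close to being counterexamples: Eliahou and Fromentin used algebraic tangles to build non-trivial knots with $V\equiv1$ modulo any given power of $2$ \cite{EF}.

Several of our tools have precedents. Bracket vectors of tangles are used in \cite{GK,EKT,Sikora}. The invariant form behind the defect is a version of Squier's form \cite{Squier}, which is applied to $q$-rationals in \cite{Etingof}. The first two derivatives of $q$-rationals at $q=1$ were computed by Lasker \cite{Lasker}. Mullins related $V'(-1)$ to the Casson--Walker invariant of the double branched cover \cite{Mullins}, and our gluing formula has the same shape as the degree two splicing formula for the LMO invariant \cite{MM}. The proofs below use only the basic properties of the Kauffman bracket, Conway's classification of rational tangles, and two matrix identities from \cite{Thomas}.

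\medskip
\textbf{Structure of the paper.} Section \ref{Sec:tangles} sets up the tangle calculus and proves that the defect is positive. Section \ref{Sec:Montesinos} treats sums of three rational tangles. Section \ref{Sec:arborescent} contains the gluing formula and the proof of the main theorem.

\section{Tangles and the deformed modular group}\label{Sec:tangles}

Throughout, $q={\rm e}^h$ and a dot denotes the derivative in $h$ at $h=0$. The symbol $\doteq$ means equality up to a factor $\pm q^j$.

For a link $L$ with $k$ components, let $J_L\in\Z\big[q^{\pm1}\big]$ be the value of $t^{(k-1)/2}V_L(t)$ at $t=-q$. It is non-zero since $V_L(1)=(-2)^{k-1}$. Up to $\doteq$, it is independent of orientations and multiplicative under connected sum. Write
\[
J_L=(q-1)^m\widetilde J_L\qquad\text{with}\qquad \widetilde J_L\in\Z\big[q^{\pm1}\big],\quad \widetilde J_L(1)\neq0,
\]
and put
\[
d(L)=\big|\widetilde J_L(1)\big|,\qquad \Theta(L)=-\frac{{\rm d}^2}{{\rm d}h^2}\Big|_{h=0}\log\big|\widetilde J_L\big({\rm e}^h\big)\big|.
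\]
The positive integer $d(L)$ equals the determinant $|J_L(1)|$ whenever the latter is non-zero. Under connected sum, $d$ is multiplicative and $\Theta$ is additive. Both are unchanged by mirror image, which inverts $q$. An unlink has $J_L\doteq(q-1)^{k-1}$, hence $d=1$ and $\Theta=0$.

\subsection{Algebraic tangles}

Tangles have four ends and may contain closed components. We write $[0]$ for two horizontal arcs, $[\infty]$ for two vertical arcs, $[\pm1]$ for the two single crossings, and $X+Y$ for the horizontal sum. The link $N(X)$ is obtained by joining the two upper ends and the two lower ends of $X$. A \emph{move} is one of the operations $X\mapsto X+[\pm1]$, $X\mapsto[\pm1]+X$, or the rotation $X\mapsto\rho X$ by a quarter turn.

The \emph{rational tangles} are those obtained from $[0]$ by moves. By Conway's theorem \cite{Conway,GK} they are classified by their fraction $r/s\in\mathbb{Q}\cup\{\infty\}$, on which the moves act by $x\mapsto x\pm1$ and $x\mapsto-1/x$. We denote them by $[r/s]$, with $r$, $s$ coprime and $s\geq0$.

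An \emph{expression} of size $1$ is a rational tangle. An expression of size $n_1+n_2$ is a sum of two expressions of sizes $n_1$ and $n_2$, followed by moves. A tangle is \emph{algebraic} if it has an expression. We call an expression \emph{essential} if every summand of size $1$ occurring in it has denominator at least $2$. Expressions of size $1$ count as essential.

A link is \emph{arborescent} if it has a presentation $N(X+Y)$ with two expressions $X$, $Y$. Since $N(X)=N(X+[0])$, these are all the closures of algebraic tangles. The size of a presentation is the sum of the sizes of $X$ and $Y$. The \emph{size} of the link is the least size of a presentation.

Isotopies of diagrams on the sphere give
\begin{equation}\label{Eq:isotopy}
N(X+Y)=N(Y+X)\qquad\text{and}\qquad N(\rho X+Y)=N(X+\rho Y).
\end{equation}
Together with the associativity of the sum, these identities allow us to transfer moves from $X$ to $Y$.

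\begin{Proposition}\label{Prop:cases}
An arborescent link $L$ of size $n$ is of one of the following types:
\begin{enumerate}
\item[$(1)$] $L=N([r/s])$ is the closure of a rational tangle,
\item[$(2)$] $L$ is a connected sum of two arborescent links of size less than $n$,
\item[$(3)$] $L=N([r_1/s_1]+[r_2/s_2]+[r_3/s_3])$ with all $s_i\geq2$,
\item[$(4)$] $L=N(X+Y)$, where $X$ and $Y$ are essential expressions whose sizes are at least $2$ and add up to $n$.
\end{enumerate}
\end{Proposition}

\begin{proof}
If $n=2$, transferring moves shows that $L$ is of type (1). Suppose that $n\geq3$ and that $L$ is not of type (2).

We claim that in every presentation $N(X+Y)$ of size $n$, both $X$ and $Y$ are essential. A summand of denominator $1$ is an integer tangle. Adding it is a sequence of moves, so the size could be lowered. Next suppose that a sum $[\infty]+Z$ or $Z+[\infty]$ occurs in $X$ or $Y$. This sum is the tangle $[\infty]$ with the link $N(Z+[\infty])$ tied into one strand by connected sum. Then $L$ is a connected sum of $N(Z+[\infty])$ and of the link obtained by replacing the sum by $[\infty]$. Both have size less than $n$, which we excluded. This proves the claim.

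Take a presentation of size $n$. If neither expression has size $1$, then $L$ is of type (4). Otherwise we may assume that $Y$ is rational and that $X$ is a sum $X_1+X_2$ followed by moves. Transferring these moves gives $L=N(X_1+X_2+X_3)$ with $X_3$ rational. The claim applies to the three presentations $N((X_i+X_{i+1})+X_{i+2})$, where indices are taken modulo $3$. If $n=3$, it shows that $L$ is of type (3). If $n>3$, we choose $i$ such that $X_{i+2}$ has size at least $2$, and $L$ is of type (4).
\end{proof}

\subsection{Bracket vectors and the flow of $D_{-1}$}

For column vectors $v_i=(P_i,Q_i)$, define
\begin{align}
v_1\oplus v_2&=\big(P_1Q_2+Q_1P_2+(q-1)P_1P_2,\ Q_1Q_2\big),\label{Eq:sum}\\
B(v_1,v_2)&=q(q-1)P_1P_2+q(P_1Q_2+Q_1P_2)+(1-q)Q_1Q_2.\label{Eq:B}
\end{align}
The symmetric bilinear form $B$ has determinant $-q\big(q^2-q+1\big)=-q\det g_q$.

\begin{Proposition}\label{Prop:vector}
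Each algebraic tangle $X$ has a non-zero vector $v_X=(P,Q)\in\Z\big[q^{\pm1}\big]^2$, well-defined up to $\doteq$, such that $v_{[0]}\doteq(0,1)$ and
\begin{enumerate}
\item[$(1)$] $v_{X+Y}\doteq v_X\oplus v_Y$,
\item[$(2)$] adding $[\pm1]$ on either side acts by $T_q^{\pm1}$, and $\rho$ acts by $S_q$,
\item[$(3)$] $J_{N(X)}\doteq qP+(1-q)Q$ and $J_{N(X+Y)}\doteq B(v_X,v_Y)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We use the Kauffman bracket \cite{Kauffman}, with variable $A$ and loop value $\delta=-A^2-A^{-2}$. Then $q=-A^{-4}$ and $q-1=A^{-2}\delta$. Expand $\langle X\rangle=f_0\langle[0]\rangle+f_\infty\langle[\infty]\rangle$ and put $(P,Q)=\big(A^2f_\infty,f_0\big)$. Up to a factor $\pm A^j$, this is an isotopy invariant.

The sum of tangles with coefficients $(f_0,f_\infty)$ and $(f_0',f_\infty')$ has coefficients $f_0f_0'$ and $f_0f_\infty'+f_\infty f_0'+\delta f_\infty f_\infty'$. This is \eqref{Eq:sum}. The crossing $[1]$ has $(f_0,f_\infty)=\big(A,A^{-1}\big)$, so the vectors of $[1]$ and $[-1]$ are $(1,1)$ and $\big({-}q^{-1},1\big)$ up to units. Adding them acts by $T_q$ and $T_q^{-1}$. The rotation exchanges $f_0$ and $f_\infty$, so it sends $(P,Q)$ to $\big(A^2Q,A^{-2}P\big)=-A^2(-Q,qP)$. By induction on an expression, $(P,Q)$ has a multiple by $\pm A^j$ with entries in $\Z\big[q^{\pm1}\big]$, which we call $v_X$.

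Finally $\langle N(X)\rangle=\delta f_0+f_\infty=-A^2(qP+(1-q)Q)$. This gives the first formula in (3), and shows that $v_X\neq0$. The second formula follows from the first and from (1).
\end{proof}

For a rational tangle we can normalize $v_{[r/s]}(1)=(r,s)$, and $P/Q$ is the $q$-rational number $[r/s]_q$. In general, put $x=P/Q$ and use the coordinate
\[
y=1+(q-1)x,
\]
in which $D_{-1}=(q-1)y\partial_y$. By \eqref{Eq:sum}, the coordinate $y$ of a sum is the product of the coordinates of the summands. So adding a fixed tangle is a flow map of $D_{-1}$, and $\log y$ is additive. The closure formula becomes
\begin{equation}\label{Eq:closure}
J_{N(X)}\doteq Q\,\frac{y-c}{q-1},\qquad\text{where}\qquad c=q-1+q^{-1}.
\end{equation}

\subsection{Transition map and defect}

The transition map satisfies \cite{Thomas}
\begin{equation}\label{Eq:transition}
g_qT_q=qT_{q^{-1}}g_q\qquad\text{and}\qquad g_qS_q=qS_{q^{-1}}g_q.
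\end{equation}
For $v=(P,Q)\in\Z\big[q^{\pm1}\big]^2$, put $H(v)=\det\big(g_qv(q),v\big(q^{-1}\big)\big)$. This Laurent polynomial vanishes at $q=1$, since $g_1$ is the identity. We define $\eta(v)$ to be its derivative there. If $v(1)=(r,s)$, expanding the determinant gives
\begin{equation}\label{Eq:eta}
\eta(v)=2\omega(v)-\big(r^2-rs+s^2\big),\qquad\text{where}\qquad\omega(v)=\dot Ps-r\dot Q.
\end{equation}

For an algebraic tangle $X$, let $\widetilde v_X$ be the quotient of $v_X$ by the highest power of $q-1$ dividing both entries. Thus $\widetilde v_X(1)\neq0$. The \emph{defect} of $X$ is the integer $\eta(X)=\eta(\widetilde v_X)$.

\begin{Proposition}\label{Prop:invariant}
The defect is well-defined and invariant under moves. Every rational tangle has defect $-1$.
\end{Proposition}

\begin{proof}
Multiplying $v$ by $\pm q^j$ does not change $H(v)$. For $M=T$ or $M=S$, equation \eqref{Eq:transition} gives
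\[
H(M_qv)=q\det\big(M_{q^{-1}}\big)H(v)=H(v).
\]
The matrices $M_q$ are invertible over $\Z\big[q^{\pm1}\big]$, so they preserve divisibility by powers of $q-1$. The last statement follows from $H((0,1))=1-q$.
\end{proof}

We now compute how $\eta$ behaves under $\oplus$ and $B$.

\begin{Proposition}\label{Prop:rules}
Let $v_1$, $v_2$ be vectors with $v_i(1)=(r_i,s_i)\neq(0,0)$, and put $\eta_i=\eta(v_i)$.
\begin{enumerate}
\item[$(1)$] If $(s_1,s_2)\neq(0,0)$, then $v_1\oplus v_2$ does not vanish at $q=1$, and
\[
\eta(v_1\oplus v_2)=s_2^2\eta_1+s_1^2\eta_2+s_1^2s_2^2.
\]
\item[$(2)$] If $s_1=s_2=0$ and $\eta_1,\eta_2>0$, then $v_1\oplus v_2=(q-1)w$, where $w(1)=(r,0)$ with $|r|\geq\sqrt{\eta_1\eta_2}$, and $\eta(w)\geq\eta_1\eta_2$.
\item[$(3)$] If $B(v_1,v_2)$ vanishes at $q=1$ and $\eta_1,\eta_2>0$, then its derivative there has absolute value at least $\sqrt{\eta_1\eta_2}$.
\end{enumerate}
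\end{Proposition}

\begin{proof}
(1) The value at $q=1$ is $(r,s)=(r_1s_2+r_2s_1,s_1s_2)$, which is non-zero. Put $\omega_i=\omega(v_i)$ and $n_i=r_i^2-r_is_i+s_i^2$. Then
\begin{align*}
\omega(v_1\oplus v_2)&=s_2^2\omega_1+s_1^2\omega_2+r_1r_2s_1s_2,\\
r^2-rs+s^2&=s_2^2n_1+s_1^2n_2+2r_1r_2s_1s_2-s_1^2s_2^2.
\end{align*}
We conclude by \eqref{Eq:eta}.

(2) Put $e_i=\eta_i/r_i^2>0$. Equation \eqref{Eq:eta} gives $\dot Q_i=-r_i(1+e_i)/2$. By \eqref{Eq:sum}, the vector $w=(P,Q)$ satisfies $Q(1)=0$ and
\[
r=r_1\dot Q_2+r_2\dot Q_1+r_1r_2=-\tfrac12r_1r_2(e_1+e_2),\qquad \dot Q=\tfrac14r_1r_2(1+e_1)(1+e_2).
\]
Hence
\[
\eta(w)=-2r\dot Q-r^2=\tfrac14r_1^2r_2^2(e_1+e_2)(1+e_1e_2).
\]
Both inequalities follow, since $e_1+e_2$ and $1+e_1e_2$ are at least $2\sqrt{e_1e_2}$.

(3) We have $r_1s_2+r_2s_1=0$, so $(r_2,s_2)=\mu(-r_1,s_1)$ for some $\mu\neq0$. Using \eqref{Eq:B} and then \eqref{Eq:eta}, we find that the derivative is
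\[
\mu\omega_1+\mu^{-1}\omega_2-\mu\big(r_1^2+s_1^2\big)=\tfrac12\big(\mu\eta_1+\mu^{-1}\eta_2\big).
\]
The two terms on the right have the same sign, which gives the bound.
\end{proof}

Recall that a vector in $\Z^2$ is \emph{primitive} if its entries are coprime.

\begin{Proposition}\label{Prop:positive}
Let $X$ be an essential expression.
\begin{enumerate}
\item[$(1)$] If $X$ has size at least $2$, then $\eta(X)\geq8$.
\item[$(2)$] If $\widetilde v_X(1)$ is primitive, then $\widetilde v_X=v_X$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We use induction on the size. For size $1$ the vector $v_X(1)$ is primitive, and there is nothing to prove. Both statements are invariant under moves, so let $X=X_1+X_2$. Put $\widetilde v_{X_i}(1)=(r_i,s_i)$ and $\eta_i=\eta(X_i)$. A summand of size $1$ has $|s_i|\geq2$ and $\eta_i=-1$. Any other summand has $\eta_i\geq8$.

Suppose that $s_1=s_2=0$. Then neither summand has size $1$. By Proposition \ref{Prop:rules}(2), we have $\eta(X)\geq64$ and $\widetilde v_X(1)=(r,0)$ with $|r|\geq8$. This vector is not primitive, so both statements hold.

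Otherwise $\widetilde v_X\doteq\widetilde v_{X_1}\oplus\widetilde v_{X_2}$, and Proposition \ref{Prop:rules}(1) applies. If both summands have size $1$, then $\eta(X)=\big(s_1^2-1\big)\big(s_2^2-1\big)-1\geq8$. If only one has, say $X_1$, then $\eta(X)=\big(s_1^2-1\big)s_2^2+s_1^2\eta_2\geq32$. If neither has, then $\eta(X)\geq8\big(s_1^2+s_2^2\big)\geq8$. This proves (1).

Still in this case, suppose that $\widetilde v_X(1)$ is primitive. Since $\oplus$ is bilinear, both vectors $\widetilde v_{X_i}(1)$ are primitive. By induction $\widetilde v_{X_i}=v_{X_i}$, and therefore $\widetilde v_X=v_X$.
\end{proof}

\section{Montesinos links}\label{Sec:Montesinos}

We now treat the links of type (3). The additive coordinate $\log y$ reduces the computation to the Taylor expansion of a single $q$-rational. We will use the following fact twice. If $\ell=xh+ah^2+\beta h^3+O\big(h^4\big)$ with $x\neq0$, then
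\begin{equation}\label{Eq:Taylor}
\text{the coefficient of $h^2$ in }\ \log\frac{{\rm e}^\ell-1}{xh}\ \text{ is }\ \frac a2+\frac{x^2}{24}+\frac\beta x-\frac{a^2}{2x^2}.
\end{equation}
This follows from $\log\frac{{\rm e}^\ell-1}{\ell}=\frac\ell2+\frac{\ell^2}{24}+O\big(\ell^4\big)$.

\subsection{Expansion of $q$-rationals}

For $s\geq1$ and $v_{[r/s]}=(P,Q)$, put
\[
\ell_{r/s}=\log\big(1+(q-1)[r/s]_q\big)\qquad\text{and}\qquad\nu(r/s)=\frac{{\rm d}^2}{{\rm d}h^2}\Big|_{h=0}\log\big|Q\big({\rm e}^h\big)\big|.
\]

\begin{Proposition}\label{Prop:expansion}
We have
\[
\ell_{r/s}=\frac rsh+\frac12\Big(1-\frac1{s^2}\Big)h^2+\beta(r/s)h^3+O\big(h^4\big),
\]
where $|\beta(r/s)|\leq s/12$. In addition, $\nu(r/s)\leq(s-1)^2/4$.
\end{Proposition}

\begin{proof}
Put $x=r/s$. By \eqref{Eq:eta} and Proposition \ref{Prop:invariant}, the derivative of $[x]_q$ at $h=0$ is $\frac12\big(x^2-x+1-s^{-2}\big)$. This gives the first two coefficients.

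The action of $T_q$ gives $\ell_{x+1}=\ell_x+h$. So $\beta$ is $1$-periodic and vanishes on integers. For $r\neq0$, the action of $S_q$ gives
\[
\big({\rm e}^{\ell_x}-1\big)\big({\rm e}^{\ell_{-1/x}}-1\big)=-{\rm e}^{-h}\big({\rm e}^h-1\big)^2.
\]
Divide by $-h^2$, take logarithms and compare the coefficients of $h^2$. On the right we get $1/12$. Using \eqref{Eq:Taylor} on the left and simplifying, we obtain
\begin{equation}\label{Eq:reciprocity}
\beta(r/s)=\frac{r^2}{s^2}\beta(-s/r)+\frac{r^4-5r^2s^2+s^4+3}{12rs^3}.
\end{equation}
We bound $\beta$ by induction on $s$. For $s\geq2$ we may assume that $0<|r|\leq s/2$. The numerator in \eqref{Eq:reciprocity} then lies between $-s^4/4$ and $s^4$. If $|r|=1$, the first term vanishes and the bound follows. If $|r|\geq2$, we get
\[
|\beta(r/s)|\leq\frac14\cdot\frac{|r|}{12}+\frac s{24}<\frac s{12}.
\]

Since $T_q$ does not change $Q$, the function $\nu$ is also $1$-periodic and vanishes on integers. So let $0<r<s$. By the Euclidean algorithm, $v_{[r/s]}$ is obtained from $(1,1)$ by $n\geq1$ steps, each of which is either $T_q$ or $q^{-1}T_qS_qT_q$, that is,
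\[
(P,Q)\mapsto(qP+Q,Q)\qquad\text{or}\qquad(P,Q)\mapsto(qP,qP+Q).
\]
Hence $Q$ is a polynomial of degree at most $n$ with non-negative coefficients. The sum $P(1)+Q(1)$ starts at $2$ and increases at each step. The last step is of the second kind, so $s\geq n+1$. Now $\nu(r/s)$ is the variance of the probability distribution given by the coefficients of $Q/s$. This distribution is supported in $[0,s-1]$, so its variance is at most $(s-1)^2/4$.
\end{proof}

\begin{Remark}
Equation \eqref{Eq:reciprocity} is a form of Apostol's reciprocity law for the Dedekind sums of order three \cite{Apostol}. The appearance of generalized Dedekind sums at this order was found in \cite{Lasker}.
\end{Remark}

\subsection{Sums of three rational tangles}

\begin{Proposition}\label{Prop:Montesinos}
Let $L=N([r_1/s_1]+[r_2/s_2]+[r_3/s_3])$ with all $s_i\geq2$, and suppose that $d(L)=1$. Then $\Theta(L)\geq48$. Equality holds exactly when $L$ is the $(3,5)$-torus knot or its mirror image.
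\end{Proposition}

\begin{proof}
Let $Q_i$ be the second entry of $v_{[r_i/s_i]}$, and put
\[
p=s_1s_2s_3,\qquad x=\sum_i\frac{r_i}{s_i},\qquad\chi=1-\sum_i\frac1{s_i^2},\qquad\tau=\sum_i\beta(r_i/s_i).
\]
We have $\log c=h^2+O\big(h^4\big)$. The additivity of $\log y$, equation \eqref{Eq:closure} and Proposition \ref{Prop:expansion} give
\begin{equation}\label{Eq:JMontesinos}
J_L\doteq c\,Q_1Q_2Q_3\,\frac{{\rm e}^\Lambda-1}{{\rm e}^h-1},\qquad\Lambda=\sum_i\ell_{r_i/s_i}-\log c=xh+\frac\chi2h^2+\tau h^3+O\big(h^4\big).
\end{equation}

Suppose that $x=0$. Then the $s_i$ are not all equal to $2$, so $p>8$ and $\chi>1/4$. By \eqref{Eq:JMontesinos} we get $d(L)=p\chi/2>1$, which is excluded. Hence $x\neq0$ and
\[
1=d(L)=p|x|=|r_1s_2s_3+s_1r_2s_3+s_1s_2r_3|.
\]
In particular the $s_i$ are pairwise coprime. Applying \eqref{Eq:Taylor} to $\Lambda$ and to $h$ in \eqref{Eq:JMontesinos}, we find
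\begin{equation}\label{Eq:ThetaMontesinos}
\Theta(L)=\frac{\chi^2}{4x^2}-\frac{2\tau}x-\sum_i\nu(r_i/s_i)-\frac\chi2-\frac{23+x^2}{12}.
\end{equation}

Arranged in increasing order, the $s_i$ are at least $2$, $3$ and $5$. So $\sum\nu(r_i/s_i)\leq\frac14\sum s_i^2-\frac{17}4$ by Proposition \ref{Prop:expansion}. The last two terms of \eqref{Eq:ThetaMontesinos} subtract less than $5/2$. Using also $|\tau|\leq\frac1{12}\sum s_i$, we obtain
\begin{equation}\label{Eq:lower}
\Theta(L)\geq\frac{\chi^2p^2}4-\frac p6\sum_is_i-\frac14\sum_is_i^2.
\end{equation}
Furthermore,
\[
\chi\geq\frac{539}{900},\qquad\frac1p\sum_is_i\leq\frac16+\frac1{10}+\frac1{15}=\frac13,\qquad\frac1{p^2}\sum_is_i^2\leq\frac1{36}+\frac1{100}+\frac1{225}=\frac{19}{450}.
\]
Therefore $\Theta(L)\geq(0.0896-0.0556-0.0106)p^2>p^2/50$. This exceeds $48$ as soon as $p\geq60$.

The remaining triples are $(2,3,7)$ and $(2,3,5)$. For the first one, the right-hand side of \eqref{Eq:lower} is larger than $168-84-16=68$. For the second one, we may assume that $x=1/30$ by taking the mirror image. This determines each $r_i$ modulo $s_i$. After moving integer twists between the summands, the fractions are $-1/2$, $1/3$ and $1/5$. In any order they give the $(-2,3,5)$-pretzel knot, which is the $(3,5)$-torus knot. Up to mirror image it has $J_L\doteq q^4+q^6-q^{10}$, so $\Theta(L)=10^2-4^2-6^2=48$.
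\end{proof}

\section{Arborescent links}\label{Sec:arborescent}

\subsection{Gluing formula}

Let $X$ and $Y$ be algebraic tangles with $v_X(1)=(r_1,s_1)$ and $v_Y(1)=(r_2,s_2)$. By \eqref{Eq:B}, the determinant of $N(X+Y)$ is $|r_1s_2+r_2s_1|$. If it equals $1$, then both vectors are primitive. In this case we denote by $X_0$ and $Y_0$ the rational tangles with fractions $r_1/s_1$ and $r_2/s_2$.

\begin{Theorem}\label{Thm:gluing}
If $N(X+Y)$ has determinant $1$, then so do $N(X+Y_0)$ and $N(X_0+Y)$, and
\[
\Theta(N(X+Y))=\Theta(N(X+Y_0))+\Theta(N(X_0+Y))+\tfrac12(\eta(X)+1)(\eta(Y)+1).
\]
\end{Theorem}

\begin{proof}
Let $v$, $w$, $v_0$, $w_0$ be the vectors of $X$, $Y$, $X_0$, $Y_0$. We choose the signs such that $v(1)=v_0(1)$ and $w(1)=w_0(1)$. Then $B(v,w)$, $B(v,w_0)$, $B(v_0,w)$ and $B(v_0,w_0)$ have the same value $\pm1$ at $q=1$. This proves the first statement. The link $N(X_0+Y_0)$ is the closure of a rational tangle with numerator $\pm1$, so it is the unknot and $B(v_0,w_0)\doteq1$.

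By \eqref{Eq:eta} and $\eta(X_0)=-1$, we have
\[
\det(v,v_0)=(\omega(v)-\omega(v_0))h+O\big(h^2\big)=\tfrac12(\eta(X)+1)h+O\big(h^2\big),
\]
and similarly for $\det(w,w_0)$. The multiplicativity of determinants gives
\[
B(v,w)B(v_0,w_0)-B(v,w_0)B(v_0,w)=-q\big(q^2-q+1\big)\det(v,v_0)\det(w,w_0).
\]
Hence
\[
\frac{B(v,w)B(v_0,w_0)}{B(v,w_0)B(v_0,w)}=1-\tfrac14(\eta(X)+1)(\eta(Y)+1)h^2+O\big(h^3\big).
\]
We conclude by taking the second derivative of the logarithm and using Proposition \ref{Prop:vector}(3).
\end{proof}

\begin{Remark}
Here is an example. Take $X=[1/2]+[1/3]$ and $Y=\rho([1/2]+[2/3])$, with fractions $5/6$ and $-6/7$. Both have defect $23$. The knots $N(X+Y_0)$ and $N(X_0+Y)$ are of type (3), with denominators $(2,3,7)$ and $(2,3,5)$, and \eqref{Eq:ThetaMontesinos} gives them the values $216$ and $48$. So the theorem predicts $\Theta=216+48+288=552$. A direct computation with Proposition \ref{Prop:vector} gives
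\[
J_{N(X+Y)}\doteq1+q+q^2+q^3+q^5-q^6-q^7-q^8-q^9,
\]
for which indeed $\Theta=19^2+191=552$.
\end{Remark}

\subsection{Detection of unlinks}

We can now prove the main result.

\begin{Theorem}\label{Thm:main}
Let $L$ be an arborescent link with $d(L)=1$. Then either $L$ is an unlink or $\Theta(L)\geq48$. If $L$ is a knot with $\Theta(L)=48$, then it is the $(3,5)$-torus knot or its mirror image.
\end{Theorem}

\begin{proof}
We use induction on the size $n$ of $L$ and go through the types of Proposition \ref{Prop:cases}.

In type (1), the determinant of $L=N([r/s])$ is $|r|$. So $d(L)=1$ forces $r=0$ or $r=\pm1$, and $L$ is the two-component unlink or the unknot.

In type (2), both summands have $d=1$, since $d$ is multiplicative. By induction, each of them is an unlink or has $\Theta\geq48$. A connected sum of unlinks is an unlink and $\Theta$ is additive, so the first statement holds for $L$. If $L$ is a knot with $\Theta(L)=48$, then one summand is the unknot and the other one is $L$. So the second statement also follows by induction.

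Type (3) is Proposition \ref{Prop:Montesinos}.

In type (4), Proposition \ref{Prop:positive}(1) gives $\eta(X)\geq8$ and $\eta(Y)\geq8$. Up to a unit, $J_L$ is the product of $b=B(\widetilde v_X,\widetilde v_Y)$ with a power of $q-1$. If $b(1)=0$, then Proposition \ref{Prop:rules}(3) gives $d(L)=|\dot b|\geq8$, which is excluded. Hence $|b(1)|=d(L)=1$. It follows that $\widetilde v_X(1)$ and $\widetilde v_Y(1)$ are primitive. By Proposition \ref{Prop:positive}(2) we have $\widetilde v_X=v_X$ and $\widetilde v_Y=v_Y$. So $L$ has determinant $1$, and Theorem \ref{Thm:gluing} applies.

The links $N(X+Y_0)$ and $N(X_0+Y)$ are arborescent, have determinant $1$ and have size less than $n$. By induction they satisfy $\Theta\geq0$. Since $r^2-rs+s^2$ is odd for a primitive vector $(r,s)$, equation \eqref{Eq:eta} shows that $\eta(X)$ and $\eta(Y)$ are odd. So they are at least $9$, and
\[
\Theta(L)\geq\tfrac12(\eta(X)+1)(\eta(Y)+1)\geq50.\qedhere
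\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:intro}]
If $L$ has the Jones polynomial of an unlink, then $\widetilde J_L\doteq1$. So $d(L)=1$ and $\Theta(L)=0$, and $L$ is an unlink by Theorem \ref{Thm:main}.
\end{proof}

\begin{Remark}\label{Rk:knots}
A knot $K$ has $V_K(-1)\equiv1\pmod4$, so determinant $1$ means that $V_K(-1)=1$. The first two derivatives of $V_K\big({-}{\rm e}^h\big)$ at $h=0$ are $-V_K'(-1)$ and $V_K''(-1)-V_K'(-1)$. Hence $\Theta(K)=V_K'(-1)^2+V_K'(-1)-V_K''(-1)$, and Theorem \ref{Thm:intro2} is the case of knots in Theorem \ref{Thm:main}.
\end{Remark}

The result has a counterpart for tangles.

\begin{Corollary}
If an algebraic tangle $X$ satisfies $v_X\doteq v_{[r/s]}$, then $X=[r/s]$.
\end{Corollary}

\begin{proof}
Take an expression of $X$ of least size. It has no integer summand. Suppose that it contains a sum of $[\infty]$ and some $Z$. As in the proof of Proposition \ref{Prop:cases}, $X$ is obtained from an expression $X'$ of smaller size by a connected sum with the arborescent link $C=N(Z+[\infty])$. Thus $v_X\doteq J_Cv_{X'}$. The entries of $v_{[r/s]}$ generate the unit ideal of $\Z\big[q^{\pm1}\big]$, so $J_C\doteq1$. By Theorem \ref{Thm:main}, $C$ is the unknot. Then $X=X'$, which contradicts minimality.

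So the expression is essential. Since $\eta(X)=-1$, it has size $1$ by Proposition \ref{Prop:positive}(1). Hence $X$ is rational, and its fraction is $r/s$.
\end{proof}

\subsection{Speculations about other knots}

Our argument does not settle Jones's question for arbitrary knots. The form $B$ and the defect make sense for all tangles, but we control the sign of the defect only for the algebraic ones. The links of \cite{Thistlethwaite,EKT} show that Theorem \ref{Thm:main} fails for general links.

For two rational summands with coprime denominators, Proposition \ref{Prop:rules} gives $\eta+1=\big(s_1^2-1\big)\big(s_2^2-1\big)$. This is $12\Delta''(1)$ for the symmetrized Alexander polynomial $\Delta$ of the $(s_1,s_2)$-torus knot. It suggests that, when $v_X(1)$ is primitive, the defect can be read from the Alexander polynomial of the double branched cover of $X$. It would be interesting to make this precise, and to find other classes of tangles on which $\eta+1$ has a fixed sign.

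\end{document}
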